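\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathpazo,amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\parhead}[1]{\medskip\noindent{\bfseries #1}\hskip 0.9em}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Planted}{\mathsf{P}}
\newcommand{\Null}{\mathsf{N}}
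\newcommand{\OU}{\mathrm{U}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\ldlr}{\chi^2_D(\Planted\,\|\,\Null)}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}

\title{The Low-Degree Likelihood Ratio Controls\\ Every Low-Degree Polynomial in Gaussian Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bound on the low-degree likelihood ratio (LDLR) controls the \emph{expectations} of low-degree polynomials.
Hsieh, Kane, Kothari, Li, Mohanty, and Tiegel asked whether it also controls their \emph{distributions} once noise is added.
In Gaussian space, they proved this for constant-size connected subgraph counts and for symmetric polynomials of degree $O(\log n/\log\log n)$.

We answer their question for an arbitrary polynomial in Gaussian space.
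Let $\Planted$ be any distribution on $\R^N$ whose degree-$D$ LDLR against the standard Gaussian vanishes. We show:
\begin{enumerate}
\item For every polynomial $p$ of degree $o(D^{1/6})$, the law of $p$ under a noisy version of $\Planted$ is within total variation distance $o(1)$ of its null law. Neither $p$ nor $\Planted$ needs to be symmetric.
\item Even without noise, no threshold function of such a polynomial distinguishes $\Planted$ from the null. In particular, $\mathrm{poly}(k/\eta)$ matching moments fool degree-$k$ threshold functions of Gaussians to error $\eta$. The previous bound was doubly exponential in $k$.
\item If $\Planted$ is permutation-invariant and $D\ge C\log N$, then the noisy version of $\Planted$ is itself statistically indistinguishable from the null. The logarithm is necessary.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Many average-case problems ask us to tell a \emph{planted} distribution $\Planted$ from a \emph{null} distribution $\Null$.
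A standard piece of evidence that such a problem is hard is a calculation showing that low-degree polynomials have nearly the same mean under both \cite{Hop18,KWB19}.
In this paper $\Null=\calN(0,I_N)$.
This includes Gaussian matrix and tensor models, whose independent entries we list as a vector.

\begin{definition}[LDLR and noise]
For a distribution $\Planted$ on $\R^N$ with finite moments of order $D$, let
\[
\ldlr \coloneqq \sup_{1\le \deg f\le D}\frac{(\E_\Planted f-\E_\Null f)^2}{\Var_\Null f},
\]
where $f$ ranges over real polynomials.
For $\eps\in(0,1)$, let $\OU_\eps\Planted$ be the law of $\sqrt{1-\eps}\,x+\sqrt{\eps}\,g$ for independent $x\sim\Planted$ and $g\sim\Null$.
\end{definition}

Hopkins \cite{Hop18} conjectured that, for permutation-invariant $\Planted$, a bound on this quantity at polylogarithmic degree rules out all polynomial-time tests on the noisy distribution.
The conjecture and its quasi-polynomial version are now known to be false \cite{Mao26,BHJK25}.
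It is therefore important to know which tests an LDLR bound does rule out.

\parhead{Hardness against restricted tests.}
Hsieh, Kane, Kothari, Li, Mohanty, and Tiegel \cite{HKK26} began a systematic study of this problem.
They settled the case of permutation-invariant Boolean vectors.
In Gaussian space, assuming $\ldlr\le\delta$ and a constant noise rate, they proved two total variation bounds.
\begin{itemize}
\item For vectors in $\R^n$, the joint law of the symmetric polynomials of degree at most $k\le O(\log n/\log\log n)$ changes by at most $\delta^{\Omega(1)}k^{k/2}+n^{-1/2}$, provided $D\ge Ck^2\log n$ \cite[Theorem 1.2]{HKK26}.
\item For $n\times n$ matrices, the law of the signed count of a fixed connected graph changes by $O(\delta^{\Omega(\eps^2)}+n^{-\Omega(\eps^2)})$, provided $D\ge\log n\log\log n$ \cite[Theorem 1.3]{HKK26}.
\end{itemize}
Chen and Li then treated planted subgraphs of small treewidth in sparse random graphs \cite{CL26a}, and all tests based on the eigenvalues of a noisy Gaussian matrix \cite{CL26b}.
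There are also lower bounds against polynomial threshold functions for particular planted models, such as non-Gaussian component analysis \cite{DKLP25} and noisy random lifts \cite{Yu26}.

Each of these results uses special structure in the statistic or in $\Planted$.
The question that motivates \cite{HKK26} has no such restriction:
\begin{center}
\emph{If the LDLR vanishes, is $\dtv\big(p(\Null),p(\OU_\eps\Planted)\big)=o(1)$ for every low-degree polynomial $p$?}
\end{center}

\parhead{Bounded independence.}
Already for $\delta=0$ and the single event $\{p>0\}$, this is close to an old problem in pseudorandomness.
Following the quadratic case \cite{DKN10}, Kane \cite{Kan11} showed that $O_k(\eta^{-2^{O(k)}})$-wise independence fools degree-$k$ threshold functions of Gaussians to error $\eta$; see also \cite{STW24}.
To our knowledge this remains the best dimension-free bound.
Polynomial bounds are known when $p$ depends on few directions \cite{KSV26}.
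There are also pseudorandom generators with good dependence on $k$ \cite{OST20,KM22}.
These sum many independent moment-matching vectors, so they do not apply to a general $\Planted$.

\subsection{Our Results}

Our main theorem answers the question above.

\begin{theorem}[See Theorem \ref{thm:poly-full} for the full version]\label{thm:poly}
There is an absolute constant $C$ for which the following holds.
Let $\eps\in(0,1)$, $\eta\in(0,1/2]$, $k\ge1$, and $D\ge k^6\eps^{-3}\eta^{-C}$.
Let $\Planted$ be any distribution on $\R^N$ with $\ldlr\le\delta$.
Then every polynomial $p$ of degree at most $k$ satisfies
\[
\dtv\big(p(\Null),\,p(\OU_\eps\Planted)\big)\le \tfrac12\sqrt\delta+(1+\sqrt\delta)\,\eta .
\]
More precisely, if an event $\{p\in E\}$ has probability $\pi$ under $\Null$, then its probability under $\OU_\eps\Planted$ differs from $\pi$ by at most $\sqrt{\delta\pi(1-\pi)}+(1+\sqrt\delta)\eta$.
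\end{theorem}

Nothing depends on the dimension, and the noise rate may tend to zero.
The second statement is useful when the LDLR is merely bounded.
If $\delta=O(1)$ and $D\eps^3/k^6\to\infty$, then no test based on the value of $p$ has both error probabilities tending to zero.

As an example, the signed count of a graph with $k$ edges is a polynomial of degree $k$.
Theorem \ref{thm:poly} therefore extends \cite[Theorem 1.3]{HKK26} from connected graphs of constant size to all graphs with $o(D^{1/6})$ edges, and to linear combinations of their counts.
Subgraphs of size $O(\log n)$, which \cite[Remark 1.3]{HKK26} asks for, are covered once $D=\omega(\log^6 n)$.
So are traces of powers of a matrix after an entrywise polynomial transformation, which lie outside the eigenvalue theorem of \cite{CL26b}.

\parhead{Threshold functions.}
Noise is needed in Theorem \ref{thm:poly}, since $\Planted$ may be discrete.
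It is not needed for tests that compare polynomials with thresholds.

\begin{theorem}[See Theorem \ref{thm:ptf-full} for the full version]\label{thm:ptf}
There is an absolute constant $C$ for which the following holds.
Let $\eta\in(0,1/2]$, $k,m\ge1$, $D\ge k^6(m/\eta)^C$, and $\ldlr\le\delta$.
If $p_1,\dots,p_m$ have degree at most $k$ and $f$ is any $[0,1]$-valued function of the bits $\Ind[p_1>0],\dots,\Ind[p_m>0]$, then
\[
\Big|\E_\Planted f-\E_\Null f\Big|\le\tfrac12\sqrt\delta+(1+\sqrt\delta)\,\eta .
\]
\end{theorem}

For $\delta=0$ and $m=1$, this replaces the doubly exponential bound of \cite{Kan11} by a polynomial one.

\parhead{Symmetric vectors.}
For vectors we remove the restriction to low-degree statistics altogether.

\begin{theorem}[See Theorem \ref{thm:vector-full} for the full version]\label{thm:vector}
For every $\eps\in(0,1)$ and $A\ge1$ there is a constant $C$ such that the following holds for $n\ge2$ and $D\ge C\log n$.
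If $\Planted$ is an $S_n$-symmetric distribution on $\R^n$ with $\ldlr\le\delta$, then
\[
\dtv(\Null,\OU_\eps\Planted)\le\tfrac12\sqrt\delta+C(1+\sqrt\delta)\,n^{-A}.
\]
\end{theorem}

For a non-symmetric $\Planted$, the same bound holds for all symmetric statistics.
This strengthens \cite[Theorem 1.2]{HKK26} in three ways.
The degree of the statistic is unrestricted, the required $D$ does not grow with that degree, and the factor $k^{k/2}$ is gone.
It also proves the Gaussian vector case of Hopkins's conjecture, against tests of any running time.

\begin{remark}[Tightness]
Appendix \ref{app:lower} shows that Theorem \ref{thm:vector} fails for $D\le c\log n$, and that Theorems \ref{thm:poly} and \ref{thm:ptf} fail for $k=2D$.
We do not claim that the exponent $6$ is optimal.
The Boolean analogue of Theorem \ref{thm:poly} is false.
The linear function $\sum_i2^ix_i$ determines a Boolean input, so the analogue would contradict the example of \cite{Mao26}.
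\end{remark}

\begin{remark}[What we do not prove]
The additive error in Theorem \ref{thm:poly} is polynomially small in $D$.
For a fixed connected graph and polylogarithmic $D$, the additive term $n^{-\Omega(\eps^2)}$ of \cite{HKK26} is smaller.
That paper also asks about the joint law of a list of polynomials.
We handle thresholds of arbitrary lists (Theorem \ref{thm:ptf}) and lists of symmetric polynomials of a vector (Theorem \ref{thm:vector}).
Total variation closeness for a general list remains open.
\end{remark}

\section{Technical Overview}

\subsection{Background and Notation}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_q$ for the norm of $L^q(\Null)$.
Expectations without a subscript are Gaussian, and $g$ always denotes a fresh standard Gaussian of the appropriate dimension.
Let $h_k$ be the orthonormal Hermite polynomials.
For $z\in\mathbb C$, the operator $\M_z$ multiplies the degree-$j$ Hermite component of a function by $z^j$.
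For real angles,
\[
\M_{\cos\theta}f(x)=\E f(\cos\theta\cdot x+\sin\theta\cdot g).
\]
On functions we put $\OU_\eps=\M_{\sqrt{1-\eps}}$, so that $\E_{\OU_\eps\Planted}f=\E_\Planted\OU_\eps f$.

\subsection{Lower Bounds for Arbitrary Polynomials}

The Gaussian arguments of \cite{HKK26} expand the characteristic function of a statistic in its moments, which requires those moments to grow slowly.
The moments of a general polynomial $p$ need not even determine its law.
We instead bound the test from above and below by polynomials in the input $x$, and these are not functions of $p(x)$.
We describe the construction for the test $\Ind[p>0]$.

\parhead{Step 1: Local certificates.}
For any number $\ell>0$, the polynomial $R_\ell=(p/\ell-1)^2$ satisfies $|\Ind[p>0]-1|\le R_\ell$ everywhere.
A similar inequality holds for $\ell<0$.
This certificate is useful only where $p\approx\ell$.
So we label a point $y$ by the value $p(y)$, rounded to a small relative error.
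A polynomial of degree $k$ has small relative change when a typical point is perturbed by an angle $\theta=1/\mathrm{poly}(k)$.
Results of this kind are due to Kane \cite{Kan13}, O'Donnell, Servedio, and Tan \cite{OST20}, and Kelley and Meka \cite{KM22}.
As a result, the label rarely changes under such a perturbation.

\parhead{Step 2: A partition of unity by squares.}
Let $a_\ell(x)$ be the probability that a perturbation of $x$ has label $\ell$.
Since the label is stable, $\sum_\ell a_\ell^2\approx1$.
If polynomials $s_\ell$ approximate the $a_\ell$, we can patch the certificates together with the weights $s_\ell^2$.
These weights are nonnegative everywhere, so the patched inequality holds everywhere.
Only its \emph{error} has to be estimated, and this is done under the Gaussian measure.
Braverman's proof that bounded independence fools $\mathrm{AC}^0$ \cite{Bra10} similarly combines an algebraic guarantee with an approximation in the mean.

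\parhead{Step 3: Exponentially accurate approximation.}
The certificates can have norm $k^{O(k)}$, so the approximation must have error $k^{-O(k)}$, in a norm stronger than $L^2$.
Truncating the Hermite expansion does not give this.
We use complex hypercontractivity and a conformal map, as in the work of Mendel and Naor \cite{MN14} and Eskenazis and Ivanisvili \cite{EI20} on tail spaces.
This gives error $\xi$ in $L^8$ with degree $\mathrm{poly}(1/\theta)\log(1/\xi)$, in any dimension.

\parhead{From thresholds to total variation.}
With a little noise, the conditional law of $p$ given a typical input is nearly Gaussian.
This idea is used for subgraph counts in \cite{HKK26}.
We label a point by the rounded mean and standard deviation of that Gaussian, and Stein's method supplies a polynomial certificate.
There may now be $k^{O(k)}$ labels, but their number enters the degree only through its logarithm.

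\subsection{Lower Bounds for Symmetric Vectors}

As in the Boolean proof of \cite{HKK26}, we discard a rare event so that the remaining $\chi^2$-divergence is polynomial in $n$, and let further noise remove the high degrees.
For a fixed input, the symmetrized noisy distribution has $\chi^2$-divergence given by a permanent.
Following Han and Niles-Weed \cite{HN24}, we bound this permanent through the spectrum of a Gram matrix.
The entries of that matrix are sums over coordinates, which the LDLR controls once large coordinates are given small weights.

\section{Technical Preliminaries}

\subsection{Sandwiching Polynomials}

If $\ldlr\le\delta$ and $\deg f\le D$, then by definition
\begin{equation}\label{eq:ldlr}
\Big|\E_\Planted f-\E f\Big|\le\sqrt{\delta\Var f},\qquad\text{and so}\qquad \E_\Planted f\le(1+\sqrt\delta)\|f\|_2 .
\end{equation}

\begin{definition}
A measurable $u:\R^N\to[0,1]$ is \emph{$(D,\eta)$-sandwiched} if there are polynomials $q_-,q_+$ of degree at most $D$ with $q_-\le u\le q_+$ everywhere and $\|q_+-q_-\|_2\le\eta$.
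\end{definition}

\begin{lemma}\label{lem:sandwich}
If $u$ is $(D,\eta)$-sandwiched and $\ldlr\le\delta$, then $|\E_\Planted u-\E u|\le\sqrt{\delta\Var u}+(1+\sqrt\delta)\eta$.
\end{lemma}
\begin{proof}
Since $\|q_+-u\|_2\le\eta$, \eqref{eq:ldlr} gives $\E_\Planted u\le\E_\Planted q_+\le\E u+\eta+\sqrt\delta(\sqrt{\Var u}+\eta)$.
The lower bound follows in the same way from $q_-$.
\end{proof}

\subsection{Gaussian Polynomials}

\begin{fact}\label{fact:poly}
Let $p$ be a nonzero polynomial of degree at most $k$, where $k\ge1$.
\begin{enumerate}[(i)]
\item \emph{(Hypercontractivity \cite{OD14})} $\|p\|_q\le(q-1)^{k/2}\|p\|_2$ for $q\ge2$.
\item \emph{(Carbery--Wright \cite{CW01})} $\Prob[|p|\le t\|p\|_2]\le C_0kt^{1/k}$ for $t>0$, where $C_0\ge1$ is absolute.
\item $\Var p\le\E|\nabla p|^2\le k\Var p$.
\item \emph{(Pisier \cite{Pis86})} $\|p-\E p\|_4\le3\,\||\nabla p|\|_4$.
\end{enumerate}
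\end{fact}

We also use Mehler's formula on the diagonal,
\begin{equation}\label{eq:mehler}
\sum_{k\ge0}r^kh_k(t)^2=(1-r^2)^{-1/2}\exp\Big(\frac{rt^2}{1+r}\Big)\qquad(0<r<1),
\end{equation}
and Rosenthal's inequality in the following form \cite{Pin94}.
For i.i.d.\ centered $Z_1,\dots,Z_n$ and $q\ge2$,
\begin{equation}\label{eq:rosenthal}
\Big\|\sum_iZ_i\Big\|_q\le O\big(\sqrt{qn}\,\|Z_1\|_2+qn^{1/q}\|Z_1\|_q\big).
\end{equation}

\subsection{Approximation in \texorpdfstring{$L^8$}{L8}}

\begin{fact}[Complex hypercontractivity at exponent $8$ \cite{Wei79,Epp89}]\label{fact:lens}
If $z\in\mathbb C$ satisfies $6\,|\mathrm{Im}\,z|\le\sqrt7\,(1-|z|^2)$, then $\|\M_zh\|_8\le\|h\|_8$ for every polynomial $h$ on $\R^N$.
\end{fact}

The next lemma is a dual form of the tail-space estimates in \cite{MN14,EI20}.
We prove it in Appendix \ref{app:approx}.

\begin{lemma}\label{lem:approx}
Let $\theta\in(0,\pi/2)$, $\xi\in(0,1)$, and let $f:\R^N\to[0,1]$ be measurable.
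There is a real polynomial $s$ of degree $O\big(\theta^{-9/2}\log\frac2{\theta\xi}\big)$ with $\|\M_{\cos\theta}f-s\|_8\le\xi$.
\end{lemma}

\section{Gaussian Space I: Arbitrary Low-Degree Polynomials}\label{sec:poly}

\parhead{Notation.}
Given an angle $\theta$, let $x\sim\Null$, and let $y,y'$ be conditionally independent copies of $\cos\theta\cdot x+\sin\theta\cdot g$.
The pair $(x,y)$ is exchangeable, so given $y$, the vector $x$ has the law of $\cos\theta\cdot y+\sin\theta\cdot g$.
We write $\|\cdot\|_{q\mid y}$ for the $L^q$ norm conditional on $y$.

\begin{theorem}[Formal version of Theorem \ref{thm:poly}]\label{thm:poly-full}
There is an absolute constant $C$ such that, for all $\eps\in(0,1)$ and $\eta\in(0,1/2]$, every polynomial $p$ of degree at most $k$, and every Borel set $E\subseteq\R$, the function $\OU_\eps\Ind[p\in E]$ is $(k^6\eps^{-3}\eta^{-C},\eta)$-sandwiched.
\end{theorem}

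Theorem \ref{thm:poly} follows by Lemma \ref{lem:sandwich}, since $\OU_\eps$ preserves means and does not increase variances.

\parhead{Outline of this section.}
We state three lemmas and deduce the theorem from them.
Their proofs are in Sections \ref{sec:local}--\ref{sec:stein}.

\parhead{Helper lemmas.}
The first lemma patches local certificates into a sandwich.

\begin{lemma}[Localization]\label{lem:local}
Let $\theta\in(0,1]$, $\eta\in(0,1/2]$, $B\ge1$, and let $u:\R^N\to[0,1]$ be measurable.
Let $\lab:\calG\to\calL$ be a measurable map from a set $\calG\subseteq\R^N$ to a finite set $\calL$. Suppose that:
\begin{enumerate}[(a)]
\item for each $\ell\in\calL$ there are $c_\ell\in[0,1]$ and a polynomial $R_\ell$ of degree at most $K$ with $|u-c_\ell|\le R_\ell$ everywhere and $\|R_\ell\|_4\le B$;
\item $\|R_{\lab(y)}(x)\|_{2\mid y}\le\eta$ for every $y\in\calG$;
\item with probability at least $1-\eta^4$, both $y$ and $y'$ lie in $\calG$ and $\lab(y)=\lab(y')$.
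\end{enumerate}
Then $u$ is $(D,14\eta)$-sandwiched for some $D\le K+O\big(\theta^{-9/2}\log\frac{|\calL|B}{\eta\theta}\big)$.
\end{lemma}

The second is the form of local stability that we need.
It is a variant of results in \cite{Kan13,OST20,KM22}.

\begin{lemma}[Local stability]\label{lem:stable}
Let $k\ge1$ and $\beta\in(0,1/2]$.
There is $\kappa=O\big(\frac k\beta\log\frac{2k}\beta\big)$, with $\kappa\ge1$, such that the following holds for every nonzero polynomial map $F:\R^N\to\R^r$ of degree at most $k$.
All $y$ outside a set of Gaussian measure $\beta$ are \emph{stable for $F$}, meaning that $F(y)\ne0$ and
\[
\big(\E|F(\cos s\cdot y+\sin s\cdot g)-F(y)|^8\big)^{1/8}\le\kappa s\,|F(y)|\qquad\text{for all }0\le s\le1/\kappa .
\]
\end{lemma}

The third is a routine application of Stein's method; compare \cite{NP12}.

\begin{lemma}[Normal approximation]\label{lem:stein}
Let $q$ be a polynomial, and put $\mu=\E q$, $v=\E\nabla q$, and $V=\E|\nabla q-v|^2$.
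For $\alpha\in\R$ and $b>0$,
\[
\dtv\big(q(\Null),\calN(\alpha,b^2)\big)\le8\sqrt Q,\qquad\text{where}\quad
Q=\frac{(\mu-\alpha)^2}{b^2}+\Big(\frac{|v|^2}{b^2}-1\Big)^2+\frac V{b^2}.
\]
\end{lemma}

We define labels by rounding to a shifted grid.
For a width $\zeta\in(0,1/2]$ and a shift $\omega\in[0,1)$, write $[t]_\omega=\zeta\lfloor t/\zeta+\omega\rfloor$. Then
\begin{equation}\label{eq:round}
|[t]_\omega-t|\le\zeta,\qquad\text{and for uniform $\omega$,}\qquad \Prob_\omega\big[[t]_\omega\ne[t']_\omega\big]\le|t-t'|/\zeta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:poly-full}]
We may assume that $p$ is nonconstant.
After an affine change of $p$ and $E$, we have $\E p=0$ and $\Var p=1$.
It suffices to obtain error $14\eta$, since we can then rescale $\eta$ and enlarge $C$.

\parhead{Choosing parameters.}
Let $\beta=\eta^4/16$, and take $\kappa$ from Lemma \ref{lem:stable}.
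For a small absolute constant $c$, put
\[
\zeta=c\eta,\qquad \nu=\frac{\zeta\eta^4}{200},\qquad \varphi=\min\Big\{\sqrt\eps,\frac\nu{2\kappa}\Big\},\qquad\theta=\nu\varphi,\qquad \tau=\Big(\frac\beta{2C_0k}\Big)^k .
\]
Since $\sin^2\varphi\le\eps$, we have $\OU_\eps=\M_\rho\M_{\cos\varphi}$ for some $\rho\in[0,1]$.
The operator $\M_\rho$ preserves pointwise inequalities, and it increases neither degrees nor $L^2$ norms.
It is therefore enough to sandwich $u=\M_{\cos\varphi}\Ind[p\in E]$.

\parhead{The certificates.}
For each $x$, let $q_x(g)=p(\cos\varphi\cdot x+\sin\varphi\cdot g)$, so that $u(x)=\Prob[q_x(g)\in E]$.
Let $\mu(x),v(x),V(x)$ be the quantities of Lemma \ref{lem:stein} for $q_x$.
They are polynomials in $x$.
For a pair $\ell=(\alpha,b)$, the resulting $Q_\ell(x)$ is a polynomial of degree at most $4k$. Set
\[
c_\ell=\Prob[\calN(\alpha,b^2)\in E],\qquad R_\ell=\frac\eta2+\frac{32}\eta Q_\ell .
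\]
Then $|u-c_\ell|\le8\sqrt{Q_\ell}\le R_\ell$ everywhere.

\parhead{The labels.}
Define $\alpha(y)=\M_{\cos\theta}\mu(y)$ and $b(y)=\sin\varphi\,|\nabla p(y)|$.
Let $\calG$ be the set of $y$ that are stable for $\nabla p$ and satisfy $\tau\le|\nabla p(y)|\le1/\tau$ and $|\alpha(y)|\le1/\tau$.
We have $1\le\E|\nabla p|^2\le k$ and $\|\alpha\|_2\le1$.
Lemma \ref{lem:stable}, Carbery--Wright applied to $|\nabla p|^2$, and Markov's inequality give $\Prob[y\notin\calG]\le4\beta=\eta^4/4$.
For shifts $\omega_1,\omega_2$ to be chosen, let $\lab(y)=(\hat\alpha,\hat b)$, where
\[
\hat b=\exp\big([\log b(y)]_{\omega_1}\big),\qquad\hat\alpha=\hat b\cdot[\alpha(y)/\hat b]_{\omega_2}.
\]
On $\calG$ we have $\tau\varphi/4\le\hat b\le2/\tau$ and $|\hat\alpha|\le3/\tau$.
So the number of labels is polynomial in $1/(\tau\varphi\zeta)$.
By Jensen's inequality and hypercontractivity, each of $\mu$, $|v|^2$, and $V$ has $L^8$ norm $2^{O(k)}$.
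Hence condition (a) of Lemma \ref{lem:local} holds with
\begin{equation}\label{eq:count}
\log(|\calL|B)=O\Big(k\log\frac{k}{\eta\eps}\Big).
\end{equation}

\parhead{Verifying (b).}
Fix $y\in\calG$, and let $z=\cos\varphi\cdot x+\sin\varphi\cdot g$.
Given $y$, the vector $z$ is a perturbation of $y$ by the angle $\arccos(\cos\theta\cos\varphi)\le2\varphi$.
Since $\nabla q_x(g)=\sin\varphi\,\nabla p(z)$, stability gives
\[
\big\|\,|\nabla q_x(g)-\sin\varphi\,\nabla p(y)|\,\big\|_{8\mid y}\le2\kappa\varphi\,b(y)\le\nu b(y).
\]
Now $v(x)$ is the mean of $\nabla q_x(g)$ over $g$, and $V(x)\le\E_g|\nabla q_x(g)-\sin\varphi\,\nabla p(y)|^2$.
Jensen's inequality therefore yields
\begin{equation}\label{eq:v}
\big\|\,|v(x)|-b(y)\big\|_{8\mid y}\le\nu b(y),\qquad\|V(x)\|_{4\mid y}\le\nu^2b(y)^2 .
\end{equation}
Next, $\nabla\mu=\cot\varphi\cdot v$.
Apply Fact \ref{fact:poly}(iv) to $g\mapsto\mu(\cos\theta\cdot y+\sin\theta\cdot g)$, whose mean is $\alpha(y)$. This gives
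\begin{equation}\label{eq:mu}
\|\mu(x)-\alpha(y)\|_{4\mid y}\le3\sin\theta\cot\varphi\,(1+\nu)\,b(y)\le6\nu b(y).
\end{equation}
By \eqref{eq:round}--\eqref{eq:mu} and $\nu\le\zeta$, the quantities $(\mu(x)-\hat\alpha)/\hat b$, $|v(x)|^2/\hat b^2-1$, and $\sqrt{V(x)}/\hat b$ all have conditional $L^4$ norm $O(\zeta)$.
Thus $\|Q_{\lab(y)}(x)\|_{2\mid y}=O(\zeta^2)$, which is at most $\eta^2/64$ when $c$ is small enough.
This proves (b) for every choice of shifts.

\parhead{Verifying (c).}
For $y\in\calG$, let
\[
\Delta(x,y)=\frac{|\mu(x)-\alpha(y)|+\big|\,|v(x)|-b(y)\big|}{b(y)} .
\]
By \eqref{eq:v} and \eqref{eq:mu}, $\E[\Delta(x,y)\mid y]\le7\nu$.
Suppose $y,y'\in\calG$, and write $\Delta=\Delta(x,y)+\Delta(x,y')$.
If $\Delta\le1/2$, then comparing with $|v(x)|$ and $\mu(x)$ shows that
\[
|\log b(y)-\log b(y')|\le2\Delta,\qquad|\alpha(y)-\alpha(y')|\le e\Delta\, b(y)\le5\Delta\,\hat b ,
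\]
where $\hat b$ is the rounded value for $y$.
Choose $\omega_1,\omega_2$ independently and uniformly.
By \eqref{eq:round}, applied first to $\omega_1$ and then to $\omega_2$, the two labels differ with probability at most $7\Delta/\zeta$.
This bound is trivial if $\Delta>1/2$.
The event in (c) thus fails with probability at most $\eta^4/2+98\nu/\zeta\le\eta^4$ on average over the shifts.
We fix shifts for which (c) holds.

\parhead{The degree.}
We have $1/\theta\le\eta^{-O(1)}(k\log2k+\eps^{-1/2})$.
By \eqref{eq:count}, Lemma \ref{lem:local} gives degree at most
\[
\eta^{-O(1)}\big(k\log2k+\eps^{-1/2}\big)^{9/2}\,k\log(2k/\eps)\le k^6\eps^{-3}\eta^{-O(1)} .\qedhere
\]
\end{proof}

\subsection{Localization}\label{sec:local}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $a_\ell(x)=\Prob[y\in\calG,\ \lab(y)=\ell\mid x]$.
This is $\M_{\cos\theta}$ applied to an indicator, and $\sum_\ell a_\ell\le1$.
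Condition (c) says that $\E\sum_\ell a_\ell^2\ge1-\eta^4$.
Since $0\le1-\sum_\ell a_\ell^2\le1$, it follows that
\begin{equation}\label{eq:unity}
\Big\|1-\sum_\ell a_\ell^2\Big\|_4\le\eta .
\end{equation}
Also, $0\le\sum_\ell a_\ell^2R_\ell\le\sum_\ell a_\ell R_\ell=\E[\Ind_\calG(y)R_{\lab(y)}(x)\mid x]$.
By (b) and Jensen's inequality,
\begin{equation}\label{eq:cert}
\Big\|\sum_\ell a_\ell^2R_\ell\Big\|_2\le\eta .
\end{equation}
Let $\xi=\eta/(3|\calL|B)$.
Lemma \ref{lem:approx} gives polynomials $s_\ell$ of degree at most $d=O\big(\theta^{-9/2}\log\frac{|\calL|B}{\eta\theta}\big)$ with $\|s_\ell-a_\ell\|_8\le\xi$.
By H\"older's inequality, $\|s_\ell^2-a_\ell^2\|_4\le3\xi$.
Put $S=\sum_\ell s_\ell^2$.
Then \eqref{eq:unity}, \eqref{eq:cert}, and $\|R_\ell\|_4\le B$ give
\[
\|1-S\|_4\le2\eta,\qquad\Big\|\sum_\ell s_\ell^2R_\ell\Big\|_2\le2\eta .
\]
At every point of $\R^N$,
\[
\Big|u-\sum_\ell c_\ell s_\ell^2\Big|\le u\,|1-S|+\sum_\ell s_\ell^2\,|u-c_\ell|
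\le\eta+\frac{(1-S)^2}\eta+\sum_\ell s_\ell^2R_\ell\eqqcolon H .
\]
The polynomial $H$ has $\|H\|_2\le\eta+4\eta+2\eta$.
So $q_\pm=\sum_\ell c_\ell s_\ell^2\pm H$ is a sandwich with error $14\eta$ and degree at most $4d+K$.
\end{proof}

\subsection{Local Stability}\label{sec:stable}

As in the work of Kane \cite{Kan13}, we restrict to a random circle.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Let $y,g\sim\Null$ and $\xi\sim\calN(0,I_r)$ be independent.
With $t=\tan(s/2)$, we have $\cos s=\frac{1-t^2}{1+t^2}$ and $\sin s=\frac{2t}{1+t^2}$. Hence
\begin{equation}\label{eq:circle}
(1+t^2)^kF(\cos s\cdot y+\sin s\cdot g)=\sum_{j=0}^{2k}F_j(y,g)\,t^j ,
\end{equation}
where $F_0=F(y)$ and $F_j$ is a polynomial of degree at most $j$ in $g$.
Put $c_j=\langle\xi,F_j\rangle$, and note that $c_0\ne0$ almost surely.

\parhead{The roots are not too close.}
The trigonometric polynomial $f(s)=\langle\xi,F(\cos s\cdot y+\sin s\cdot g)\rangle$ equals $e^{-iks}G(e^{is})$ for a polynomial $G$ of degree at most $2k$.
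Substituting $e^{is}=\frac{1+it}{1-it}$ gives
\[
\sum_jc_jt^j=(1-it)^{2k}\,G\Big(\frac{1+it}{1-it}\Big)=c_0\prod_{l=1}^{2k}(1+b_lt).
\]
Each root $z$ of $G$ contributes a factor with $b_l=i\frac{1+z}{1-z}$, and any remaining factors have $b_l=-i$.
For $z\ne0$ with $\arg z\in[-\pi,\pi]$,
\[
\Big|\frac{1+z}{1-z}\Big|\le\max\big\{1,\cot(|\arg z|/2)\big\}\le\frac\pi{|\arg z|}.
\]
Rotating the pair $(y,g)$ by an independent uniform angle preserves its law.
It translates $f$, so it makes the argument of each nonzero root uniform.
After this rotation, each $|b_l|$ exceeds any $T\ge1$ with probability at most $1/T$.
So $\E\min\{|b_l|,\lambda\}\le1+\log\lambda$ for $\lambda\ge1$.
By Markov's inequality, $\Lambda=\sum_l|b_l|$ satisfies
\[
\Prob[\Lambda>\lambda]\le2k(1+\log\lambda)/\lambda\le\beta/4
\]
for a suitable $\lambda=O\big(\frac k\beta\log\frac{2k}\beta\big)$ with $\lambda\ge k$.
Thus all $y$ outside a set of measure $\beta$ have $F(y)\ne0$ and $\Prob[\Lambda>\lambda\mid y]\le1/4$.
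Fix such a $y$.

\parhead{From probability to moments.}
By Chebyshev's inequality, $|c_0|\le2|F(y)|$ with probability at least $3/4$.
So with probability at least $1/2$ over $(g,\xi)$,
\[
|c_j|\le|c_0|\,\Lambda^j/j!\le2|F(y)|\,\lambda^j/j! .
\]
The polynomial $c_j$ has degree at most $j+1$ in $(g,\xi)$.
Carbery--Wright and hypercontractivity give, for $j\ge1$,
\[
\big\|\,|F_j|\,\big\|_{8\mid y}\le\|c_j\|_{8\mid y}\le7^{(j+1)/2}\big(2C_0(j+1)\big)^{j+1}\cdot\frac{2|F(y)|\lambda^j}{j!}\le(C_1\lambda)^j|F(y)| ,
\]
where $C_1\ge1$ is absolute.
Let $\kappa=3C_1\lambda$ and $0\le s\le1/\kappa$, so that $t\le s$ and $C_1\lambda t\le1/3$.
By \eqref{eq:circle}, the norm to be bounded is at most
\[
\Big(\sum_{j\ge1}(C_1\lambda t)^j+1-(1+t^2)^{-k}\Big)|F(y)|\le(2C_1\lambda t+kt^2)|F(y)|\le\kappa s|F(y)| .\qedhere
\]
\end{proof}

\subsection{Normal Approximation}\label{sec:stein}

\begin{proof}[Proof of Lemma \ref{lem:stein}]
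We may assume $Q\le1$, so $|v|\le\sqrt2\,b$. Write
\[
W=\frac{q(g)-\alpha}b=\frac{\mu-\alpha}b+\frac{\langle v,g\rangle}b+r(g).
\]
Then $\E r=0$, and $\E r^2\le\E|\nabla r|^2=V/b^2\le Q$.
Let $f:\R\to[0,1]$ be continuous.
Stein's equation $\psi'(t)-t\psi(t)=f(t)-\E_{\calN(0,1)}f$ has a $C^1$ solution with $|\psi|\le\sqrt{\pi/2}$ and $|\psi'|\le2$ \cite[Chapter 3]{NP12}.
Gaussian integration by parts in the term $\langle v,g\rangle\psi(W)$ gives
\[
\E f(W)-\E_{\calN(0,1)}f=\E\Big[\psi'(W)\Big(1-\frac{|v|^2}{b^2}-\frac{\langle v,\nabla r\rangle}b\Big)\Big]-\E\Big[\psi(W)\Big(\frac{\mu-\alpha}b+r\Big)\Big].
\]
The right side has absolute value at most $(2+2\sqrt2+2\sqrt{\pi/2})\sqrt Q\le8\sqrt Q$.
The supremum of the left side over continuous $f:\R\to[0,1]$ is the total variation distance.
\end{proof}

\section{Gaussian Space II: Threshold Functions Without Noise}

We keep the notation of Section \ref{sec:poly}.
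Theorem \ref{thm:ptf} follows from Lemma \ref{lem:sandwich} and the next result.

\begin{theorem}[Formal version of Theorem \ref{thm:ptf}]\label{thm:ptf-full}
There is an absolute constant $C$ such that, for $\eta\in(0,1/2]$ and polynomials $p_1,\dots,p_m$ of degree at most $k$, every $[0,1]$-valued function $u$ of the bits $\Ind[p_1>0],\dots,\Ind[p_m>0]$ is $(k^6(m/\eta)^C,\eta)$-sandwiched.
\end{theorem}

\begin{proof}
Discard zero polynomials, and normalize so that $\|p_i\|_2=1$.
Again it suffices to obtain error $14\eta$.
Let $\beta=\eta^4/(12m)$, take $\kappa$ from Lemma \ref{lem:stable}, and put
\[
\zeta=\frac\eta{4m},\qquad\theta=\frac{\zeta\eta^4}{8m\kappa},\qquad\tau=\Big(\frac\beta{C_0k}\Big)^k .
\]
Let $\calG$ be the set of $y$ that are stable for every $p_i$ and satisfy $\tau\le|p_i(y)|\le1/\tau$ for every $i$.
Then $\Prob[y\notin\calG]\le3m\beta=\eta^4/4$.
Define $\lab(y)=(\ell_1,\dots,\ell_m)$ by
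\[
\ell_i=\operatorname{sign}(p_i(y))\cdot\exp\big([\log|p_i(y)|]_{\omega_i}\big).
\]

\parhead{Verifying (a).}
Let $c_\ell$ be the value of $u$ on the bits $\Ind[\ell_i>0]$, and let $R_\ell=\sum_i(p_i/\ell_i-1)^2$.
If $\Ind[p_i(x)>0]\ne\Ind[\ell_i>0]$ for some $i$, then $R_\ell(x)\ge1$.
Hence $|u-c_\ell|\le R_\ell$ everywhere.
There are $O(\zeta^{-1}\log(1/\tau))$ possible values of each $\ell_i$, and $\|R_\ell\|_4\le m(1+2\cdot7^{k/2}/\tau)^2$.
So $\log(|\calL|B)=O((k+m)\log(km/\eta))$.

\parhead{Verifying (b).}
For $y\in\calG$, stability gives $\|p_i(x)/\ell_i-1\|_{4\mid y}\le e^\zeta\kappa\theta+e^\zeta-1\le4\zeta$.
Thus $\|R_{\lab(y)}(x)\|_{2\mid y}\le16m\zeta^2\le\eta$.

\parhead{Verifying (c).}
Given $y$, the vector $y'$ is a perturbation of $y$ by the angle $\arccos(\cos^2\theta)\le2\theta$.
So for $y\in\calG$, the quantity $\Delta_i=|p_i(y')/p_i(y)-1|$ has conditional mean at most $2\kappa\theta$.
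If $\Delta_i\le1/2$, then $p_i(y)$ and $p_i(y')$ have the same sign, and the logarithms of their absolute values differ by at most $2\Delta_i$.
For a uniform shift $\omega_i$, the $i$th coordinates of the labels then differ with probability at most $2\Delta_i/\zeta$.
This bound is trivial if $\Delta_i>1/2$.
On average over the shifts, the event in (c) fails with probability at most $\eta^4/2+4m\kappa\theta/\zeta=\eta^4$.
We fix shifts for which (c) holds.

Since $1/\theta\le(m/\eta)^{O(1)}k\log2k$, Lemma \ref{lem:local} gives degree at most $(m/\eta)^{O(1)}(k\log2k)^{11/2}$.
This is at most $k^6(m/\eta)^{O(1)}$.
\end{proof}

\section{Gaussian Space III: Full Indistinguishability for Vectors}

\parhead{Notation.}
In this section $N=n$, and $\eps\in(0,1)$ and $A\ge1$ are fixed.
All constants may depend on them, and we may assume that $n$ is large.
Put $\rho=(1-\eps)^{1/4}$, so that $\OU_\eps=\M_\rho\M_\rho$.
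Here $y$ denotes a sample from $\Planted$.
An event holds \emph{with high probability} if it fails with probability $O((1+\sqrt\delta)n^{-2A})$.

\begin{theorem}[Formal version of Theorem \ref{thm:vector}]\label{thm:vector-full}
There is a constant $C$ such that the following holds if $D\ge C\log n$ and $\ldlr\le\delta$.
For every symmetric measurable $f:\R^n\to[0,1]$,
\[
\Big|\E_{\OU_\eps\Planted}f-\E f\Big|\le\sqrt{\delta\Var f}+C(1+\sqrt\delta)\,n^{-A}.
\]
\end{theorem}

If $\Planted$ is symmetric, then $\OU_\eps\Planted$ has a symmetric density.
Its total variation distance from $\Null$ is then attained on a symmetric set, which gives Theorem \ref{thm:vector}.

\parhead{Outline of this section.}
We reduce the theorem to a bound on a permanent, which we prove in Section \ref{sec:kernel} using two lemmas from Section \ref{sec:vector-helpers}.

For $t\in\R$, let $\Psi(t)=(\rho^kh_k(t))_{k\ge0}$, which is square-summable by \eqref{eq:mehler}.
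Let $K(y)$ be the squared norm of the projection of $\Psi(y_1)\otimes\dots\otimes\Psi(y_n)$ onto symmetric tensors. That is,
\[
K(y)=\frac1{n!}\per\big(\langle\Psi(y_i),\Psi(y_j)\rangle\big)_{i,j\le n}.
\]
For $f\in L^2(\Null)$, the value $\M_\rho f(y)$ is the inner product of that tensor product with the Hermite coefficients of $f$.
If $f$ is symmetric, Cauchy--Schwarz therefore gives
\begin{equation}\label{eq:kernel}
|\M_\rho f(y)|\le\|f\|_2\sqrt{K(y)}\qquad\text{for all }y\in\R^n.
\end{equation}

\begin{lemma}\label{lem:kernel}
There is a constant $B$ such that, if $D\ge B\log n$ and $\ldlr\le\delta$, then $K(y)\le n^B$ with high probability.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:vector-full}]
By Lemma \ref{lem:approx}, there is a polynomial $s_0$ of degree $O(\log n)$ with $\|\M_\rho f-s_0\|_8\le n^{-A-B}$.
Averaging over $S_n$, we may take $s_0$ symmetric.
Let $u=\OU_\eps f$ and $s=\M_\rho s_0$.
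Then $\|u-s\|_8\le n^{-A}$, and \eqref{eq:ldlr} gives
\[
\Big|\E_\Planted s-\E f\Big|\le n^{-A}+\sqrt\delta\big(\sqrt{\Var f}+n^{-A}\big),\qquad
\E_\Planted s^2\le(1+\sqrt\delta)\|s\|_4^2\le4(1+\sqrt\delta).
\]
When $K(y)\le n^B$, \eqref{eq:kernel} gives $|u(y)-s(y)|\le n^{-A}$.
Otherwise we use $|u-s|\le1+|s|$.
By Cauchy--Schwarz and Lemma \ref{lem:kernel}, $\E_\Planted|u-s|=O((1+\sqrt\delta)n^{-A})$.
Combining the estimates proves the theorem.
\end{proof}

\subsection{A Permanent Bound and a Cutoff}\label{sec:vector-helpers}

The use of Wick's formula and the AM--GM inequality in the next proof follows \cite{HN24}.

\begin{lemma}\label{lem:perm}
Let $v_1,\dots,v_n$ be real square-summable sequences indexed by $k\ge0$. Write
\[
\Gamma=\frac1n\sum_iv_iv_i^\top=\begin{pmatrix}\Gamma_{00}&b^\top\\ b&\Gamma'\end{pmatrix},
\]
and suppose that $\Gamma_{00}\le1$ and $\|\Gamma'\|_{\mathrm{op}}\le\rho$. Then
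\[
\frac1{n!}\per(\langle v_i,v_j\rangle)\le\exp\Big(\frac{n|b|^2+\Tr\Gamma'}{1-\rho}\Big).
\]
\end{lemma}
\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the top eigenvalues of $\Gamma$; all others vanish.
Let $z$ be a standard complex Gaussian vector with coordinates $z_j$ along the corresponding eigenvectors.
By Wick's formula and the AM--GM inequality,
\[
\per(\langle v_i,v_j\rangle)=\E\prod_i|\langle v_i,z\rangle|^2\le\E\Big(\sum_j\lambda_j|z_j|^2\Big)^n=n!\sum_{m_1+\dots+m_n=n}\prod_j\lambda_j^{m_j}.
\]
By interlacing, $\lambda_2\le\rho$ and $\sum_{j\ge2}\lambda_j\le\Tr\Gamma'$.
So the last sum is at most
\[
\max\{1,\lambda_1\}^n\prod_{j\ge2}(1-\lambda_j)^{-1}\le\max\{1,\lambda_1\}^n\exp\Big(\frac{\Tr\Gamma'}{1-\rho}\Big).
\]
At a unit vector $(t,x)$, the quadratic form of $\Gamma$ is at most $t^2+2t\langle b,x\rangle+\rho|x|^2\le1+|b|^2/(1-\rho)$.
This bounds $\lambda_1$ and completes the proof.
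\end{proof}

We damp large coordinates with a smooth weight. Put
\[
\vartheta=\frac{2\rho}{1+\rho},\qquad a=\frac{1-\vartheta}3,\qquad T^2=2(1+a)(1+a^2)\log n,\qquad w(t)=\Prob[\,|t+ag|\le T\,].
\]

\begin{lemma}\label{lem:cutoff}
The function $w$ takes values in $(0,1]$ and has the following properties.
\begin{enumerate}[(i)]
\item $\E[1-w(g)]\le2n^{-1-a}$.
\item $w(t)\,|h_j(t)h_k(t)|\le O(\rho^{-(j+k)/2}n^{1-a})$ for all $t,j,k$.
\item $-\log w(t)\le O(1+t^2)\,(1-w(t))$.
\item For any constants $q,B'$ there are polynomials $\widetilde w,r$ of degree $O(\log n)$ with $|w-\widetilde w|\le r$ everywhere and $\|r\|_q\le n^{-B'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the tail bound for a Gaussian of variance $1+a^2$.

For (ii), we have $w(t)\le\exp(-(|t|-T)_+^2/2a^2)$.
Maximizing over $t$ and using $a\le1/3$ gives $w(t)e^{t^2/2}\le e^{T^2/(2(1-a^2))}\le n^{1+2a}$.
By \eqref{eq:mehler}, $|h_j(t)h_k(t)|\le O(\rho^{-(j+k)/2})e^{\vartheta t^2/2}$.
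Finally, $w(t)e^{\vartheta t^2/2}\le(w(t)e^{t^2/2})^\vartheta\le n^{1-a}$.

For (iii), if $w(t)\ge1/2$ then $-\log w(t)\le2(1-w(t))$.
Otherwise $1-w(t)\ge1/2$, and we use $w(t)\ge\Prob[|t+ag|\le1]\ge e^{-O(1+t^2)}$.

For (iv), start from the Fourier representation
\[
w(t)=\frac1\pi\int_\R\cos(\xi t)\,\frac{\sin(T\xi)}\xi\,e^{-a^2\xi^2/2}\,d\xi .
\]
Restricting to $|\xi|\le\Xi$, for a large enough $\Xi=O(\sqrt{\log n})$, changes this by at most $n^{-B'}/2$.
Obtain $\widetilde w$ by also replacing the cosine with its Taylor polynomial of degree less than an even integer $L$.
The total error is at most $r(t)=n^{-B'}/2+T\Xi\,(\Xi t)^L/L!$.
Since $\|t^L\|_q\le(qL)^{L/2}$, the second term has $L^q$ norm at most $T\Xi\,(e\Xi\sqrt{q/L})^L$.
This is at most $n^{-B'}/2$ for a large enough $L=O(\log n)$.
\end{proof}

\subsection{Bounding the Permanent}\label{sec:kernel}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
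We apply Lemma \ref{lem:perm} to $v_i=\sqrt{w(y_i)}\,\Psi(y_i)$. For these vectors,
\begin{equation}\label{eq:weighted}
K(y)=\frac{\per(\langle v_i,v_j\rangle)}{n!\prod_iw(y_i)},\qquad
\Gamma_{jk}=\frac{\rho^{j+k}}n\sum_i\phi_{jk}(y_i),\qquad\text{where }\phi_{jk}=w\,h_jh_k .
\end{equation}
Clearly $\Gamma_{00}\le1$.
We show that, with high probability,
\[
-\sum_i\log w(y_i)=O(\log n),\qquad n|b|^2=O(\log n),\qquad\|\Gamma'\|_{\mathrm{op}}\le\rho,\qquad\Tr\Gamma'=O(1).
\]
The lemma then follows from \eqref{eq:weighted} and Lemma \ref{lem:perm}.
Every polynomial to which we apply \eqref{eq:ldlr} will have degree $O(\log n)$.

\parhead{Step 1: Large coordinates.}
Let $L=\lceil\log n\rceil$.
By \eqref{eq:ldlr}, $\E_\Planted\sum_iy_i^{2L}\le(1+\sqrt\delta)\,n(4L)^L$.
So with high probability,
\begin{equation}\label{eq:max}
\max_iy_i^2=O(\log n).
\end{equation}
Next, take $\widetilde w,r$ from Lemma \ref{lem:cutoff}(iv) with $q=B'=2$, and put $\chi=1-\widetilde w+r\ge1-w\ge0$.
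By Lemma \ref{lem:cutoff}(i), both $\E\chi$ and $\E\chi^2$ are at most $3n^{-1-a}$.
For the constant $m=\lceil4A/a\rceil$, let $Z=\sum_{|S|=m}\prod_{i\in S}\chi(y_i)$.
Grouping pairs of sets by the size $j$ of their intersection gives
\[
\|Z\|_2^2\le\sum_{j=0}^mn^{2m-j}(3n^{-1-a})^{2m-j}=O(n^{-4A}).
\]
Since $Z\ge0$, \eqref{eq:ldlr} shows that $Z<1$ with high probability.
Now let $\Sigma=\sum_i(1-w(y_i))$, whose terms lie in $[0,1]$.
If $\Sigma\ge m$, then $m!\,Z\ge\Sigma(\Sigma-1)\cdots(\Sigma-m+1)\ge m!$.
So with high probability,
\begin{equation}\label{eq:outliers}
\sum_i(1-w(y_i))\le m .
\end{equation}
Together, \eqref{eq:max}, \eqref{eq:outliers}, and Lemma \ref{lem:cutoff}(iii) give $-\sum_i\log w(y_i)=O(\log n)$.

\parhead{Step 2: The first entries of $b$.}
Let $1\le k\le k_0=c_0\log n$, where $c_0$ is a small constant.
Put $H_k=n^{-1/2}\sum_ih_k(y_i)$.
Choose a constant $B_0\ge1$ with $\rho^{B_0\log n}\le n^{-3A}$, and let $m_k=\lceil B_0\log n/k\rceil$.
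If $c_0$ is small enough, then
\[
(4m_k)^{k/2}\le(8B_0\log n/k)^{k/2}\le n^{1/8}.
\]
By \eqref{eq:rosenthal} and hypercontractivity,
\[
\|H_k\|_{4m_k}\le O\big(\sqrt{m_k}+m_kn^{-1/4}(4m_k)^{k/2}\big)\le\sqrt{B_1\log n}
\]
for a constant $B_1$.
The polynomial $H_k^{2m_k}$ has degree $O(\log n)$, so \eqref{eq:ldlr} and Markov's inequality give
\[
\Prob_\Planted\big[\rho^kH_k^2>B_1\log n\big]\le(1+\sqrt\delta)\rho^{km_k}\le(1+\sqrt\delta)n^{-3A}.
\]
We take a union bound over $k\le k_0$.

By \eqref{eq:mehler}, $|h_k(t)|\le2\gamma^{-k/2}e^{\gamma t^2/2}$ for every $\gamma\in(0,1/2]$.
Choose first $\gamma$ and then $c_0$ small.
On the event \eqref{eq:max}, we then have $|h_k(y_i)|\le\sqrt n$ for all $i$ and all $k\le k_0$.
With \eqref{eq:outliers}, this gives $\sqrt n\,|b_k|\le\rho^k(|H_k|+m)$.
Hence, with high probability, $n\sum_{k\le k_0}b_k^2=O(\log n)$.

\parhead{Step 3: The remaining entries.}
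Let $X_{jk}=\frac1n\sum_i(\phi_{jk}(y_i)-\E\phi_{jk})$, and let $q\ge2$ be an even constant.
We have $\|\phi_{jk}\|_1\le1$ and $\|\phi_{0k}\|_2\le1$.
By Lemma \ref{lem:cutoff}(ii),
\[
\|\phi_{jk}\|_\infty=O(\rho^{-(j+k)/2}n^{1-a}),\qquad\|\phi_{0k}\|_\infty\le\|\phi_{kk}\|_\infty^{1/2}=O(\rho^{-k/2}\sqrt n).
\]
Insert $\|\phi\|_s^s\le\|\phi\|_\infty^{s-1}\|\phi\|_1$ and $\|\phi\|_s^s\le\|\phi\|_\infty^{s-2}\|\phi\|_2^2$, respectively, into \eqref{eq:rosenthal}.
Under the null, this yields
\begin{equation}\label{eq:null-moments}
\|X_{jk}\|_{2q}=O(\rho^{-(j+k)/2}n^{-a/2}),\qquad\sqrt n\,\|X_{0k}\|_{2q}=O(\rho^{-k/2}).
\end{equation}
The sup bound also shows that $\sum_{\max(j,k)>k_1}\rho^{j+k}|X_{jk}|\le1/n$ for every $y$, where $k_1$ is a large enough multiple of $\log n$.

For $j,k\le k_1$ we transfer \eqref{eq:null-moments} to $\Planted$.
Take new polynomials $\widetilde w,r$ from Lemma \ref{lem:cutoff}(iv), with exponent $4q$ and a large $B'$. Put
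\[
\widetilde X=\frac1n\sum_i\big((\widetilde wh_jh_k)(y_i)-\E\phi_{jk}\big),\qquad
Y=\frac1n\sum_i\big(r\cdot(h_j^2+h_k^2)\big)(y_i).
\]
These polynomials have degree $O(\log n)$, and $|X_{jk}-\widetilde X|\le Y$ everywhere.
By hypercontractivity, $\|h_j^2+h_k^2\|_{4q}\le2(8q)^{k_1}=n^{O(1)}$.
So $\|Y\|_{2q}\le1/n$ when $B'$ is large enough.
Applying \eqref{eq:ldlr} to $\widetilde X^q$ and $Y^q$ gives
\[
\Big(\E_\Planted X_{jk}^q\Big)^{1/q}\le(1+\sqrt\delta)^{1/q}\big(\|\widetilde X\|_{2q}+\|Y\|_{2q}\big)\le(1+\sqrt\delta)^{1/q}\big(\|X_{jk}\|_{2q}+2/n\big).
\]
By Minkowski's inequality and \eqref{eq:null-moments}, the two sums
\[
\sum_{j,k\le k_1}\rho^{j+k}|X_{jk}|\qquad\text{and}\qquad\sqrt n\sum_{k_0<k\le k_1}\rho^k|X_{0k}|
\]
have $L^q(\Planted)$ norms at most $(1+\sqrt\delta)^{1/q}$ times $O(n^{-a/2})$ and $O(\rho^{k_0/2})$, respectively.
Both bounds are negative powers of $n$ with exponents independent of $q$.
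Take $q$ large and apply Markov's inequality.
Restoring the indices beyond $k_1$, we find that with high probability,
\begin{equation}\label{eq:entries}
\sum_{j,k\ge0}\rho^{j+k}|X_{jk}|\le\rho-\rho^2,\qquad\sqrt n\sum_{k>k_0}\rho^k|X_{0k}|\le1 .
\end{equation}

\parhead{Conclusion.}
Under the null, $\Gamma$ has mean $\E[w\Psi\Psi^\top]\preceq\operatorname{diag}(1,\rho^2,\rho^4,\dots)$.
So the first part of \eqref{eq:entries} gives $\|\Gamma'\|_{\mathrm{op}}\le\rho$ and $\Tr\Gamma'=O(1)$.
For $k\ge1$, we have $|\E\phi_{0k}|=|\E[(1-w)h_k]|\le\sqrt{2/n}$ by Lemma \ref{lem:cutoff}(i).
So the second part gives $n\sum_{k>k_0}b_k^2=O(1)$.
With Steps 1 and 2, this proves all four estimates.
\end{proof}

\appendix

\section{Polynomial Approximation of Smoothed Functions}\label{app:approx}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Polynomials are dense in $L^8(\Null)$.
Choose a real polynomial $h$ with $\|f-h\|_8\le\xi/2$, so that $\|h\|_8\le2$.
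On the open unit disc, define
\[
\psi(z)=\tanh\big(\tfrac49\artanh z\big).
\]
Write $\frac49\artanh z=a+ib$, where $|b|<\pi/9$. Then $|\psi(z)|<1$, and
\[
\frac{2\,|\mathrm{Im}\,\psi(z)|}{1-|\psi(z)|^2}=|\tan2b|<\tan\frac{2\pi}9<\frac{\sqrt7}3 .
\]
By Fact \ref{fact:lens}, the analytic function $z\mapsto\M_{\psi(z)}h$ has $L^8$ norm at most $2$ throughout the disc.
Expand it as $\sum_jH_jz^j$.
Cauchy's estimate gives $\|H_j\|_8\le2$.
Since $\psi(0)=0$ and $\psi$ has real Taylor coefficients, $H_j$ is a real linear combination of the Hermite components of $h$ of degree at most $j$.

Let $r\in(0,1)$ satisfy $\psi(r)=\cos\theta$. Then
\[
1-r\ge\frac{1-r}{1+r}=\Big(\frac{1-\cos\theta}{1+\cos\theta}\Big)^{9/4}=\tan(\theta/2)^{9/2}\ge(\theta/2)^{9/2}\eqqcolon t .
\]
The polynomial $s=\sum_{j\le d}H_jr^j$ has degree at most $d$, and
\[
\|\M_{\cos\theta}f-s\|_8\le\frac\xi2+\frac{2r^{d+1}}{1-r}\le\frac\xi2+\frac{2e^{-td}}t .
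\]
Take $d=\lceil t^{-1}\log(4/(t\xi))\rceil$.
\end{proof}

\section{Lower Bounds on the Degree}\label{app:lower}

We use Gaussian quadrature, a standard source of moment-matching examples \cite{DKS17}.

\begin{lemma}
For every $\eps\in[0,1)$ there is $c>0$ such that the following holds for $1\le D\le c\log n$.
There is an $S_n$-symmetric $\Planted$ with $\ldlr=0$ for which a threshold function of degree $2D$ distinguishes $\OU_\eps\Planted$ from $\Null$ with probability $1-o(1)$.
Here $\OU_0\Planted=\Planted$.
\end{lemma}
\begin{proof}
Let $\mu$ be the $D$-point Gaussian quadrature rule for $\calN(0,1)$.
It is supported on the roots of $h_D$, which lie in $[-2\sqrt D,2\sqrt D]$, and it matches the first $2D-1$ Gaussian moments.
So $\Planted=\mu^{\otimes n}$ has $\ldlr=0$.

The Hermite expansion of $h_D^2$ has constant term $1$ and top term $\binom{2D}D^{1/2}h_{2D}$.
Since $\E_\mu h_D^2=0$, we get $\E_\mu h_{2D}=-\binom{2D}D^{-1/2}\le-2^{-D}$.
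Thus $p(x)=n^{-1/2}\sum_ih_{2D}(x_i)$ has mean at most $-\sqrt n\,((1-\eps)/2)^D$ under $\OU_\eps\Planted$.

By \eqref{eq:mehler}, $h_{2D}(t)^2\le2\cdot16^De^{t^2/5}$.
Also $(\sqrt{1-\eps}\,t+\sqrt\eps\,g)^2\le4D+g^2$ for $t$ in the support of $\mu$.
So the variance of $p$ under $\OU_\eps\Planted$ is $2^{O(D)}$.
Under $\Null$, the polynomial $p$ has mean $0$ and variance $1$.
For small enough $c$, Chebyshev's inequality shows that the test $p<-n^{1/4}$ succeeds with probability $1-o(1)$.
\end{proof}

\end{document}
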